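\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{\bf Chaotic Extinction in Fast Diffusion:\\
a Continuum of Rates for Compactly Supported Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that smooth, compactly supported data produce a continuum of extinction rates for $u_t=\Delta u^m$ in $\R^3$ when $m$ is slightly below the Sobolev exponent $1/5$. Every rate $\|u(\cdot,t)\|_\infty\sim(T-t)^\theta$ with $\theta$ in an interval occurs, and so does every rate whose logarithmic slope varies in that interval. In particular, extinction need not be asymptotically self-similar. The rates are generated by a Smale horseshoe in the evolution of the shape of the solution.
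\end{abstract}

\section{Introduction}

Let $u\ge0$ solve the fast diffusion problem
\begin{equation}\label{fd}
\left\{\begin{array}{ll}
u_t=\Delta u^m, & x\in\R^n,\ t>0,\\[1mm]
u(x,0)=u_0(x), & x\in\R^n,
\end{array}\right.
\end{equation}
with $n\ge3$ and $0<m<(n-2)/n$. If $u_0$ is bounded and integrable, then $u$ vanishes identically after a finite time $T$. We are interested in the possible rates at which $\|u(\cdot,t)\|_\infty$ tends to zero as $t\to T$.

The known results fall into two groups. The first concerns data with the critical tail $u_0\sim A|x|^{-2/(1-m)}$, which have infinite mass. Fila, V\'azquez and Winkler \cite{FVW} obtained for such data a whole interval of rates $(T-t)^\theta$, with $\theta$ determined by the second term of the tail. Convergence to Barenblatt and separable solutions in this class is studied in \cite{BBDGV,DS,FVWY,FW}. In all these works the behaviour at extinction is inherited from spatial infinity.

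The second group concerns rapidly decaying data, and here the known behaviour is rigid. King \cite{K} and Peletier and Zhang \cite{PZ} found that there is exactly one exponent, called anomalous, which admits a radial self-similar solution of finite mass. Galaktionov and Peletier \cite{GP} proved that this solution attracts radial solutions; see also \cite[Chapter 7]{V}. At the Sobolev exponent $m_s=(n-2)/(n+2)$, del Pino and S\'aez \cite{dPS} obtained convergence without symmetry. Little is known about nonradial solutions when $m<m_s$; see the introduction of \cite{IMS}, and \cite{BF} for bounded domains.

It is therefore natural to ask whether a continuum of rates requires a tail, and whether a solution with compactly supported data must approach some self-similar solution. We show that the answer to both questions is no.

\begin{theo}\label{thm1}
Let $n=3$. There is $m_0<m_s=1/5$ such that for every $m\in(m_0,1/5)$ there are numbers
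$$0<\theta_{min}<\theta_{max}<\frac1{1-m}$$
with the following properties, for any given $T>0$.

{\rm (i)} For every $\theta\in[\theta_{min},\theta_{max}]$ there are $0\le u_0\in C_c^\infty(\R^3)$ and $K_1,K_2>0$ such that the solution of \eqref{fd} satisfies
$$K_1(T-t)^\theta\le\|u(\cdot,t)\|_\infty\le K_2(T-t)^\theta\qquad\mbox{for } 0\le t<T.$$

{\rm (ii)} More generally, for every Lipschitz function $\Theta$ on $[0,\infty)$ with $\theta_{min}\le\Theta'\le\theta_{max}$ there are $0\le u_0\in C_c^\infty(\R^3)$ and $K_1,K_2>0$ such that
$$K_1e^{-\Theta(\tau)}\le\|u(\cdot,t)\|_\infty\le K_2e^{-\Theta(\tau)},\qquad \tau=\log\frac T{T-t},\quad 0\le t<T.$$
\end{theo}

Part (ii) contains the rates $(T-t)^\theta|\log(T-t)|^\alpha$ for all interior $\theta$ and all $\alpha\in\R$. It also gives solutions for which $\log\|u(\cdot,t)\|_\infty/\log(T-t)$ has no limit. These cannot be asymptotic to any self-similar or discretely self-similar solution.

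Our solutions consist of finitely many bubbles on concentric polygons which shrink to the origin. The ratios of the radii evolve chaotically, and the speed of shrinking depends on them. The extinction rate is then prescribed by choosing an itinerary in a horseshoe.

The reduction of a nearly critical problem to interacting bubbles goes back to Bahri \cite{B}. For $m=m_s$ it has been used in \cite{DPS,SWZ}, and by Chen, Kim and Musso \cite{CKM}, whose ancient Yamabe flows have bubbles on coaxial polygons. For the critical heat equation see \cite{KM}. Our way of finding chaos near a triple zero eigenvalue is that of \cite{ACST,IR}. Pol\'a\v cik \cite{P} realized chaotic dynamics in scalar parabolic equations by choosing the nonlinearity. Here the equation is fixed, and the adjustable parameters are the numbers of bubbles. The possibility of a chaotic approach to a singularity is discussed in \cite{EF}.

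Section 2 restates the result for a rescaled equation and introduces the particle system that governs the bubbles. Section 3 collects tools from dynamical systems. In Section 4 we find a horseshoe in the particle system, and in Section 5 we transfer it to the diffusion equation. Section 6 lists some questions.

\medskip
\noindent{\sc Notations.} From now on $n=3$, $p=1/m=5+\eps$ with $\eps>0$ small, $\beta=2/(p-1)$ and $\Gamma(x)=1/(4\pi|x|)$. We write $a\asymp b$ if $a/b$ stays between positive constants. We use freely the basic theory of bounded integrable solutions of \eqref{fd}: uniqueness, comparison, $L^1$ contraction, local equicontinuity, positivity and smoothness before extinction, and the B\'enilan--Crandall inequality $u_t\le u/((1-m)t)$; see \cite{V} and its references.

\section{The rescaled flow}

If $u$ is a solution, so is $\kappa u(x,\kappa^{m-1}t)$. We may thus take $T=1/(1-m)$. Put
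\begin{equation}\label{resc}
u(x,t)=e^{-s}v^p(x,s),\qquad T-t=Te^{-(1-m)s}.
\end{equation}
Then
\begin{equation}\label{v}
(v^p)_s=\Delta v+v^p,\qquad x\in\R^3,\ s>0 .
\end{equation}
This equation is invariant under the dilations $v\mapsto\lambda^{-\beta}v(x/\lambda,s)$. For $\eps=0$ it has the steady state $U(x)=(1+|x|^2/3)^{-1/2}$. We call
$$U_{\xi,\lambda}(x)=\lambda^{-\beta}\,U\big((x-\xi)/\lambda\big)$$
a bubble.

\subsection{Main result for the rescaled equation}

\begin{theo}\label{thm2}
There are an integer $I$ and constants $\eps_0,C>0$, $0<\gamma_1<\gamma_2$ with the following property. Let $0<\eps<\eps_0$, and let $\varrho$ be Lipschitz on $[0,\infty)$ with $-\gamma_2\eps^3\le\varrho'\le-\gamma_1\eps^3$. Then \eqref{v} has a global solution with $v^p(\cdot,0)\in C_c^\infty(\R^3)$ such that:

{\rm (i)} $\|v(\cdot,s)\|_\infty\asymp e^{-\beta\varrho(s)}$ for $s\ge0$.

{\rm (ii)} For large $s$ there are $\xi_i(s)$, $\lambda_i(s)$ with $|\xi_i|\asymp\lambda_i\asymp e^{\varrho(s)}$ and
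$$\Big|v(\cdot,s)-\sum_{i=1}^IU_{\xi_i,\lambda_i}\Big|\le C\eps\sum_{i=1}^IU_{\xi_i,\lambda_i}\qquad\mbox{in }\R^3 .$$
The constants implicit in $\asymp$ may depend on $\eps$ and $\varrho$.
\end{theo}

We add three remarks.

\noindent{\bf 1.} Theorem \ref{thm1} follows. Indeed, $\tau=(1-m)s$, and \eqref{resc} gives $\|u\|_\infty\asymp e^{-\Theta(\tau)}$ with $\Theta(\tau)=s+2\varrho(s)/(1-m)$. Hence we can take
$$\theta_{min}=\frac1{1-m}-\frac{2\gamma_2\eps^3}{(1-m)^2},\qquad \theta_{max}=\frac1{1-m}-\frac{2\gamma_1\eps^3}{(1-m)^2}.$$

\noindent{\bf 2.} On the time scale $\eps^{-3}$ the centres will follow the particle system
\begin{equation}\label{part}
\dot X_i=\mu_i^5\sum_{j\ne i}\mu_j\frac{X_j-X_i}{|X_j-X_i|^3},\qquad \mu_i\sum_{j\ne i}\frac{\mu_j}{|X_i-X_j|}=1,\qquad i=1,\dots,I,
\end{equation}
and $\lambda_i$ will be close to a fixed multiple of $\eps\mu_i^2$. For $I\ge3$ the second group of equations determines $\mu_i=\mu_i(X)>0$ uniquely and smoothly. They say that $\log\mu$ is a critical point of
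$$\sum_{i<j}\frac{\mu_i\mu_j}{|X_i-X_j|}-\sum_i\log\mu_i,$$
and this function of $\log\mu$ is coercive and has a positive definite Hessian.

\noindent{\bf 3.} Equation \eqref{v} is a gradient flow. This does not exclude recurrence of the shape, because the energy can decrease through dilation alone.

\section{Auxiliary results on horseshoes}

The finite-dimensional systems below have the form
\begin{equation}\label{drift}
\dot\sigma=S(\sigma),\qquad\dot\rho=b(\sigma),
\end{equation}
with $S,b\in C^1$. Here $\rho\in\R$ is the logarithm of a size, and $\sigma$ describes a shape. We say that \eqref{drift} has property (H) if
\begin{quote}
$S$ has two hyperbolic periodic orbits, the unstable manifold of each has a transversal intersection with the stable manifold of the other, and the time averages $b_1<b_2$ of $b$ over the two orbits are different.
\end{quote}
By the orbits in (H) we mean the two periodic orbits and two such connections. Property (H) persists under $C^1$-small changes of $S$ and $C^0$-small changes of $b$ near these orbits. It is unaffected by a change of the time unit, and by invertible affine changes of $b$.

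\begin{lem}\label{lem:steer}
Assume {\rm (H)} and let $b_1<b_-<b_+<b_2$. For every Lipschitz $\varrho$ with $b_-\le\varrho'\le b_+$ there is a solution of \eqref{drift} such that $\rho-\varrho$ is bounded on $[0,\infty)$ and $\sigma$ stays in any prescribed neighbourhood of the orbits in {\rm (H)}.
\end{lem}

\begin{proof}
The orbits in (H) form a hyperbolic set. Fix a section on each periodic orbit. By the shadowing lemma \cite[Chapter 18]{KH} there is $n_0$ such that every sequence $n_1,n_2,\dots\ge n_0$ is realized by an orbit which starts on the first section, turns $n_1$ times near the first periodic orbit, then $n_2$ times near the second, and so on. We take $\rho(0)=0$.

Suppose that two such orbits share the first $2j$ terms, and that these account for $n$ crossings of the sections. By hyperbolicity, their distance at the $i$-th crossing is at most $C(e^{-ci}+e^{-c(n-i)})$. The time and the increment of $\rho$ between crossings are Lipschitz functions on the sections. So the two values of $\rho-\varrho$ at the end of the common part differ by at most a constant $C_1$, independent of the sequence and of $j$.

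Fix $n_*$ so large that a block $(n_*,n_0)$ always lowers $\rho-\varrho$ by more than $C_1$, and a block $(n_0,n_*)$ always raises it by more than $C_1$. Having chosen $j$ blocks, let $\Delta_j$ be the value of $\rho-\varrho$ after them on some orbit that realizes them. Append the lowering block if $\Delta_j\ge0$, and the raising one otherwise. Then $\Delta_{j+1}-\Delta_j$ is bounded, and its sign is opposite to that of $\Delta_j$. Hence $\Delta_j$ is bounded, and an orbit realizing the infinite sequence has the required property.
\end{proof}

The next lemma allows us to add fast hyperbolic variables, in any number.

\begin{lem}\label{lem:fast}
Let $(S_0,b_0)$ have property {\rm (H)}. Consider a sequence of $C^1$ systems
$$\dot\sigma=S(\sigma,\zeta),\qquad\dot\zeta=Z(\sigma,\zeta),\qquad\dot\rho=b(\sigma,\zeta),$$
where $\sigma$ lies in a fixed neighbourhood of the orbits in {\rm (H)} and $\zeta=(\zeta_+,\zeta_-)$ lies in a Euclidean ball $|\zeta|\le r$. The radius and the dimension of the ball may vary along the sequence. Suppose that there are numbers $\nu\to\infty$ such that, uniformly,

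{\rm (a)} $S\to S_0$, $\partial_\sigma S\to\partial_\sigma S_0$ and $b\to b_0$;

{\rm (b)} $\pm\langle\partial_{\zeta_\pm}Z_\pm\,\eta,\eta\rangle\ge\nu|\eta|^2$ for all $\eta$, and $\|\partial_{\zeta_\mp}Z_\pm\|=o(\nu)$;

{\rm (c)} $\sup|Z(\cdot,0)|=o(\nu r)$ and $\sup\|\partial_\zeta S\|\cdot\sup\|\partial_\sigma Z\|=o(\nu)$.

\noindent Then the systems eventually have property {\rm (H)}, and the two averages converge to those of $(S_0,b_0)$.
\end{lem}

\begin{proof}
Multiply $S$ by a fixed cut-off in $\sigma$, equal to one near the orbits in (H). Given a path $\sigma(t)$, $t\in\R$, solve the equation for $\zeta_-$ forwards from $-\infty$ and that for $\zeta_+$ backwards from $+\infty$. By (b) and (c) this gives exactly one solution in the ball, and $|\zeta|\le C\nu^{-1}\sup|Z(\cdot,0)|=o(r)$. In the norm $\sup e^{-\nu|t|/2}|\cdot|$ it depends on the path with Lipschitz constant $C\nu^{-1}\sup\|\partial_\sigma Z\|$, where $C$ is absolute. The integral equation for $\sigma$ with given $\sigma(0)$ is then a contraction in that norm.

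This is the Lyapunov--Perron construction of a normally hyperbolic invariant $C^1$ graph $\zeta=h(\sigma)$, cf.\ \cite{HPS}, and it gives $\|Dh\|\le C\nu^{-1}\sup\|\partial_\sigma Z\|$. By (a) and (c), $S(\sigma,h(\sigma))\to S_0$ in $C^1$, so (H) holds on the graph. By normal hyperbolicity, the periodic orbits remain hyperbolic and the intersections remain transversal in the whole space.
\end{proof}

Our source of horseshoes is the equation
\begin{equation}\label{jerk}
x'''=c_0x+c_1x'+c_2x''+x^2 .
\end{equation}
We use two published results.

(A) For some $c_0,c_1,c_2$ the origin of \eqref{jerk} has a homoclinic orbit and eigenvalues $\alpha_1$, $-\alpha_2\pm\ii\alpha_3$ with $\alpha_3\ne0$ and $0<\alpha_2/\alpha_1<1$. After a shift of $x$, this is the theorem of Ib\'a\~nez and Rodr\'{\i}guez \cite{IR}, applied to the unfolding $x'''=c+c_1x'+c_2x''+x^2$ of the nilpotent singularity. It also follows from the computer-assisted theorem of Wilczak \cite{W}, where $c_1=-1$, $c_2=0$, and hence $\alpha_2/\alpha_1=1/2$.

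(B) (Shilnikov \cite{Sh}.) Near such a homoclinic loop there are hyperbolic periodic orbits $P_1,P_2,\dots$, each following the loop once and converging to it, such that $P_j$ and $P_{j+1}$ belong to a common hyperbolic horseshoe.

\begin{lem}\label{lem:jerk}
For the parameters in {\rm (A)}, equation \eqref{jerk} with $b=x$ has property {\rm (H)}.
\end{lem}

\begin{proof}
Averaging \eqref{jerk} over $P_j$ gives $c_0\langle x\rangle_j=-\langle x^2\rangle_j\neq0$. On the other hand $\langle x\rangle_j\to0$, since $P_j$ spends all but a vanishing fraction of its period near the origin. Hence $\langle x\rangle_j\ne\langle x\rangle_{j+1}$ for some $j$.
\end{proof}

Finally, we quote the invariant manifold and foliation theorem for maps \cite{HPS,BLZ1,BLZ2} in the special case that we need.

\begin{lem}\label{lem:im}
Let $\mathcal Q\subset\R^l$ be open, and let $A(q)$, $q\in\mathcal Q$, be self-adjoint operators on a Hilbert space with spectrum in $[0,\frac12]\cup[2,3]$. Write $\phi=\phi_s+\phi_u$ for the corresponding splitting. Let
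$$\mathcal T(q,\phi)=(q,A(q)\phi)+\mathcal R(q,\phi),\qquad\|\phi\|\le\delta_0 .$$
Assume that $A$ and $\mathcal R$ are bounded by $C_0$ in $C^5$, that $\mathcal R(\cdot,0)$ and $\partial_\phi\mathcal R(\cdot,0)$ are bounded by $C_0\eps$ in $C^4$, and that $\mathcal T$ does not change $q$ within distance $\delta_0$ of $\partial\mathcal Q$. Then there are $\delta,\eps_0,C>0$, depending only on $C_0,\delta_0,l$, such that for $\eps<\eps_0$:

{\rm (i)} The complete orbits contained in the tube $\{\|\phi_s\|,\|\phi_u\|\le\delta\}$ fill a graph $\phi=\Phi(q)$, and $\|\Phi\|_{C^3}\le C\eps$.

{\rm (ii)} The forward orbits contained in the tube fill a Lipschitz graph $\phi_u=h(q,\phi_s)$. Each of them approaches one orbit on the first graph, the distance after $j$ steps being at most $C(3/4)^j\|\phi-\Phi(q)\|$. The starting point $\varpi(q,\phi_s)\in\mathcal Q$ of the latter orbit depends continuously on $(q,\phi_s)$.
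\end{lem}

The graph transform uses only the stated bounds, which explains the uniformity of the constants. The factor $\eps$ in (i) is obtained by applying it in the variable $\phi/\eps$.

\section{A horseshoe for the particle system}

We reach \eqref{part} from \eqref{jerk} in three steps. Put
$$K(x+\ii\vartheta)=(2\cosh x-2\cos\vartheta)^{-1/2},\qquad G(x)=\frac1{2\pi}\int_0^{2\pi}K(x+\ii\vartheta)\,d\vartheta,\qquad F=G+G' .$$
The function $F$ will describe the interaction of two concentric rings of particles. We have $G(x)=e^{-|x|/2}\,{}_2F_1(\frac12,\frac12;1;e^{-2|x|})$. Consequently
\begin{equation}\label{Finf}
F(x)=\tfrac12e^{-x/2}h_+(e^{-2x}),\qquad F(-x)=\tfrac32e^{-x/2}h_-(e^{-2x})\qquad(x>0),
\end{equation}
with $h_\pm$ analytic near $0$ and $h_\pm(0)=1$. Also, $G$ is even and has a logarithmic singularity at $0$, with
\begin{equation}\label{F0}
G'(x)=O(1/|x|),\qquad F'(x)=\frac{1+o(1)}{\pi x^2}\qquad\mbox{as }x\to0 .
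\end{equation}
We consider the systems
\begin{equation}\label{ring}
\dot\rho_a=\omega_a+\sum_{a'\ne a}w_{a'}F(\rho_a-\rho_{a'}),\qquad\rho_1<\dots<\rho_J .
\end{equation}
They have the form \eqref{drift}, with $\rho=\rho_1$ and with the differences $\rho_{a+1}-\rho_a$ as shape variables.

\begin{lem}\label{lem:four}
For $J=4$ there are positive integers $w_a$ and real numbers $\omega_a$ such that \eqref{ring} has property {\rm (H)}.
\end{lem}

\begin{proof}
It suffices to find positive real $w_a$. They can then be made rational because (H) is open, and integer by a change of the time unit.

Write $w_a=2\cdot3^{1-a}u_a$ and $e^{-(\rho_{a+1}-\rho_a)/2}=3^{a-1}Y_a$. By \eqref{Finf}, $\dot\rho_a=\omega_a+E_a(Y)$ with $E_a$ analytic near $Y=0$. Up to terms $O(|Y|^3)$,
\begin{align*}
E_1&=u_2Y_1+u_3Y_1Y_2, & E_2&=u_1Y_1+u_3Y_2+3u_4Y_2Y_3,\\
E_3&=u_2Y_2+u_4Y_3+3u_1Y_1Y_2, & E_4&=u_3Y_3+9u_2Y_2Y_3 .
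\end{align*}
Let $N_a=E_a-E_{a+1}$. Any small positive $Y^*$ is an equilibrium for suitable $\omega_a$, and then
\begin{equation}\label{Y}
2\dot Y_a=Y_a\big(N_a(Y)-N_a(Y^*)\big),\qquad a=1,2,3 .
\end{equation}
For $Y^*=\eta\hat Y$ the Jacobian at $Y^*$ is $\mathsf J=\frac\eta2\mathsf M$, where $\mathsf M=\diag(\hat Y)\,DN(\eta\hat Y)$. Here
$$DN(0)=\begin{pmatrix}u_2-u_1&-u_3&0\\u_1&u_3-u_2&-u_4\\0&u_2&u_4-u_3\end{pmatrix},\qquad\det DN(0)=u_2u_3(u_4-u_3+u_2-u_1).$$

Take $\eta=0$, $u=(1,2,2,1)$ and $\hat Y_3=4$. The trace, the sum of the principal $2\times2$ minors and the determinant of $\mathsf M$ are then
$$\hat Y_1-4,\qquad 2\hat Y_1\hat Y_2+8\hat Y_2-4\hat Y_1,\qquad 0 .$$
So $\mathsf M$ is nilpotent of rank two at $\hat Y=(4,1,4)$. At that point $\partial_{u_1}\det\mathsf M\ne0$, and so the three invariants have a nonsingular derivative with respect to $(\hat Y_1,\hat Y_2,u_1)$. The right and left null vectors of $DN(0)$ are $e=(2,1,2)$ and $e^*=(1,-1,1)$, and
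$$e^*\cdot N=E_1-2E_2+2E_3-E_4=8Y_2(Y_1-3Y_3)+O(|Y|^3).$$
Thus $e^*\cdot D^2N(0)(e,e)=-64$. Also $DE_1(0)e=4$.

Now fix a small $\eta>0$. By the implicit function theorem we can choose the parameters continuously in small $h\ge0$ so that $\mathsf J$ has the characteristic polynomial
$$z^3-hc_2z^2-h^2c_1z-h^3c_0,$$
with $c_j$ as in Lemma \ref{lem:jerk}. For $h=0$ the matrix $DN(Y^*)$ has rank two, and its null vectors $e,e^*$ still satisfy
\begin{equation}\label{nondeg}
e^*\cdot D^2N(Y^*)(e,e)\ne0,\qquad DE_1(Y^*)e\ne0 .
\end{equation}

Fix a row vector $\mathsf c$ with $\mathsf ce=1$. Then $Z_j=\mathsf c\,\mathsf J^{j-1}(Y-Y^*)$, $j=1,2,3$, are coordinates for small $h$, and $\mathsf J$ becomes a companion matrix. For $h=0$ the $Z_1$-axis is spanned by $e$, and $\mathsf c\,\mathsf J^2$ is a nonzero multiple of $e^*\diag(Y^*)^{-1}$. By \eqref{Y} and \eqref{nondeg}, the coefficient $\alpha$ of $Z_1^2$ in the equation for $Z_3$ is not zero.

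Put $Z_j=h^{j+2}x_j/\alpha$ and multiply time by $h$. As $h\to0$, system \eqref{Y} converges in $C^1_{loc}$ to
$$\dot x_1=x_2,\qquad\dot x_2=x_3,\qquad\dot x_3=c_0x_1+c_1x_2+c_2x_3+x_1^2,$$
and $h^{-3}(E_1(Y)-E_1(Y^*))$ converges to a nonzero multiple of $x_1$. Lemma \ref{lem:jerk} gives (H) for small $h>0$.
\end{proof}

Next we replace a ring of weight $w_a$ by $w_a$ rings close to each other.

\begin{lem}\label{lem:unit}
There are $J$ and $\omega_1,\dots,\omega_J$ such that \eqref{ring}, with all weights equal to one, has property {\rm (H)}.
\end{lem}

\begin{proof}
Take $w_a,\omega_a$ from Lemma \ref{lem:four}, and $J=\sum w_a$. For $1\le j\le w_a$ and $\eta\to0$ put
$$\rho_{a,j}=\bar\rho_a+\eta(j+\zeta_{a,j}),\qquad\sum_j\zeta_{a,j}=0,\qquad\omega_{a,j}=\omega_a-\sum_{l\ne j}F(\eta(j-l)),$$
with $|\zeta|\le r=\sqrt\eta$. We check the hypotheses of Lemma \ref{lem:fast}, with $\zeta=\zeta_+$.

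In the average of the equations of one group, the internal terms $G'$ cancel because $G'$ is odd. By \eqref{F0}, the internal terms $G$ contribute $O(r)$, with $\zeta$-derivative $O(1)$. They do not depend on $\bar\rho$. Hence the equations for $\bar\rho_a$ converge to those of Lemma \ref{lem:four} as required in (a), and $\partial_\zeta S=O(1)$.

The field of the other groups varies by $O(\eta)$ across a group, so $Z(\cdot,0)$ and $\partial_\sigma Z$ are $O(1)$. By \eqref{F0}, $\pi\eta^2\partial_\zeta Z$ converges to the operator $\zeta_j\mapsto\sum_{l\ne j}(\zeta_j-\zeta_l)/(j-l)^2$ in each group. This operator is positive definite on vectors with zero sum. So (b) and (c) hold with $\nu=c\eta^{-2}$.
\end{proof}

In the last step the rings become polygons. The constants $\omega_a$ are produced by small differences in the numbers of vertices.

\begin{prop}\label{prop:part}
There are $I$ and $N$ such that \eqref{part}, restricted to a family of planar configurations with the symmetry of a regular $N$-gon, has property {\rm (H)} with $b_1<b_2<0$. The family is open among such symmetric configurations.
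\end{prop}

\begin{proof}
Identify the plane $x_3=0$ with $\mathbb C$, and put $X_j=e^{z_j}$, $\mu_j=y_j|X_j|^{1/2}$. Since $|X_j-X_l|^{-1}=|X_jX_l|^{-1/2}K(z_j-z_l)$, system \eqref{part} becomes
\begin{equation}\label{cyl}
\dot z_j=y_j^4\Big(-\frac12+y_j\sum_{l\ne j}y_l\nabla K(z_j-z_l)\Big),\qquad y_j\sum_{l\ne j}y_lK(z_j-z_l)=1,
\end{equation}
where $\nabla=\partial_x+\ii\partial_\vartheta$.

Take $J,\omega_a$ from Lemma \ref{lem:unit}, let $N\to\infty$, and set
$$\ell=\lfloor\log^2N\rfloor,\qquad k=N\ell,\qquad\Sigma(k)=\sum_{j=1}^{k-1}\frac1{2\sin(\pi j/k)}=\frac k\pi\big(\log k+\mathrm{const}+o(1)\big),$$
$$\kappa=k/\Sigma(k),\qquad\ell_a=\lfloor\ell(1+\kappa\omega_a)\rfloor,\qquad k_a=N\ell_a .$$
As $\kappa\to0$ and $\kappa\ell\to\infty$, we have $\Sigma(k_a)=\Sigma(k)(1+\kappa\omega_a+o(\kappa))$. We consider the $I=\sum k_a$ points
$$z_{a,j}=\rho_a+2\pi\ii j/k_a+\zeta_{a,j},\qquad j\in\mathbb Z/k_a\mathbb Z .$$
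Here $\zeta_{a,\cdot}$ is $\ell_a$-periodic, has mean zero and satisfies $\zeta_{a,-j}=\overline{\zeta_{a,j}}$. These are all the symmetric configurations near the regular polygons. We keep the differences of the $\rho_a$ near the orbits in (H) of Lemma \ref{lem:unit}, and we require $|\zeta|\le r=e^{-\sqrt N}$.

For $x$ bounded away from $0$, analyticity in $\vartheta$ gives
\begin{equation}\label{av}
\frac1N\sum_{l=1}^NK(x+\ii\vartheta+2\pi\ii l/N)=G(x)+O(e^{-cN}),
\end{equation}
also for derivatives. We first study the averaged system, in which $K(z)$ is replaced by $G(\operatorname{Re}z)$ for particles of different polygons. For this system the set $\zeta=0$ is invariant.

\smallskip
{\it Motion of the radii.} On $\zeta=0$ we have $y_{a,j}=y_a\sim\Sigma(k)^{-1/2}$. Equations \eqref{cyl} give
$$\Sigma(k_a)y_a^2=1-\kappa\sum_{a'\ne a}G(\rho_a-\rho_{a'})+o(\kappa),\qquad\dot\rho_a=y_a^4\Big(-\frac12+\kappa\sum_{a'\ne a}G'(\rho_a-\rho_{a'})+o(\kappa)\Big).$$
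After dividing the vector field by $\kappa\Sigma(k)^{-2}$, we get
\begin{equation}\label{radii}
\dot\rho_a=-\frac1{2\kappa}+\omega_a+\sum_{a'\ne a}F(\rho_a-\rho_{a'})+o(1)\qquad\mbox{in }C^1 .
\end{equation}

{\it Linearization in $\zeta$.} At $\zeta=0$ the linearized averaged system commutes with the rotation of each polygon separately. It therefore decouples into polygons and Fourier modes. We omit the index $a$, write $\zeta=\zeta_-+\ii\zeta_+$ with real $\zeta_\pm$, and let $\eta$ be the variation of $\log y$.

Let $K_j,K_j',K_j''$ be the values of $K,\partial_\vartheta K,\partial_\vartheta^2K$ at $2\pi\ii j/k_a$, $j\ne0$. Let $\mathsf K$ and $\mathsf D$ denote convolution with $K_j$ and $K_j'$. On $x=0$ we have $\partial_xK=0$, $\partial_x^2K=-K^3$ and $\partial_\vartheta^2K=2K^3-K/4\ge K^3$. Also $\sum K_j'=0$. In the time of \eqref{cyl}, the linearized equations are
\begin{align*}
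\eta+y^2\mathsf K\eta&=y^2\mathsf D\zeta_++O(\kappa)\zeta_-,\\
\dot\zeta_{-,j}&=-y^6\sum_{l\ne j}K_{j-l}^3(\zeta_{-,j}-\zeta_{-,l})+O(y^4)\eta_j+O(y^4)\zeta_{-,j},\\
\dot\zeta_{+,j}&=y^6\sum_{l\ne j}K_{j-l}''(\zeta_{+,j}-\zeta_{+,l})+y^6(\mathsf D\eta)_j .
\end{align*}

Only the modes $e^{\ii j\varphi}$ with $2\pi/\ell_a\le|\varphi|\le\pi$ occur. For $|j|\le k_a/2$, the number $K_j\asymp k/|j|$ decreases with $|j|$, and $|K'_j|\le Ck^2/j^2$. Summation by parts for $\mathsf K$, and $|\sin j\varphi|\le\min\{1,|j\varphi|\}$ for $\mathsf D$, bound the multipliers by
$$|\hat{\mathsf K}|\le Ck\log\ell,\qquad|\hat{\mathsf D}|\le Ck^2\min\{1,|\varphi|\log\ell\}.$$
The two sums over $l$ have multipliers at least $ck^3\varphi^2$, as the terms $l=j\pm1$ show. Since $y^2\sim\pi/(k\log k)$, we have $y^2\hat{\mathsf K}\to0$, and hence
$$|\hat\eta|\le C\big(y^2|\hat{\mathsf D}||\hat\zeta_+|+|\hat\zeta_-|\big).$$
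In each mode we thus obtain $y^6$ times a $2\times2$ matrix. Its off-diagonal entries are $O(k^2)$. Its diagonal entries are, respectively,
$$\mbox{at most }\ -ck^3\varphi^2+Ck\log k,\qquad\mbox{at least }\ k^3\varphi^2\Big(c-\frac{C\log^2\ell}{\log k}\Big).$$
Note that $\log^2\ell=o(\log k)$ and $k^2=o(k^3/\ell^2)$. In the time of \eqref{radii}, condition (b) of Lemma \ref{lem:fast} therefore holds at $\zeta=0$ with $\nu=ck^2/\ell^2$.

\smallskip
{\it Conclusion.} The linearization of the second equation in \eqref{cyl} with respect to $\log y$ has a bounded inverse: it is $1+o(1)$ on the above modes and $2+o(1)$ on the constants. By the implicit function theorem and \eqref{av}, for $|\zeta|\le r$ the true and the averaged vector fields are $O(k^C)$ in $C^2$, and they differ by $O(k^Ce^{-cN})$ in $C^1$. So \eqref{radii} and (b) hold for the true system on $|\zeta|\le r$, and
$$Z(\cdot,0)=O(k^Ce^{-cN}),\qquad\partial_\sigma Z=O(k^Cr),\qquad\partial_\zeta S=O(k^C).$$
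Lemma \ref{lem:fast} applies, with $b=\dot\rho_1+1/(2\kappa)$, and gives (H) for large $N$. Finally, $\dot\rho_1<0$ by \eqref{radii}.
\end{proof}

\section{Invariant manifold and proof of Theorem \ref{thm2}}

We fix the system of Proposition \ref{prop:part}. Its configurations are $\xi=e^\rho X(\sigma)$, with $\sigma$ in a relatively compact neighbourhood of the orbits in (H). All functions and parameters below have the symmetry of the $N$-gon, and the functions are even in $x_3$. Constants may depend on this system, but not on $\eps$.

With $c_*=\int U^6/(72\pi)$ and a new variable $\zeta\in\R^I$, $|\zeta|<1$, put
\begin{equation}\label{par}
\lambda_i=c_*\eps\,\mu_i(\xi)^2e^{2\zeta_i},\qquad q=(\rho/\eps,\sigma/\eps,\zeta),\qquad W=W_q=\sum_iU_{\xi_i,\lambda_i}.
\end{equation}
A dilation only shifts $\rho$. In every estimate we may therefore assume that $\eps e^\rho$ is close to $1$. Then $\lambda_i\asymp1$, $|\xi_i-\xi_j|\asymp1/\eps$, and $q\mapsto(\xi,\lambda)$ is a change of coordinates with uniformly bounded derivatives in both directions. With $d(x)=1+\min_i|x-\xi_i|$ we have $W\asymp1/d$ and $|\partial_q^jW|\le C_jW$. In this section, an estimate {\it in $C^j$} includes $j$ derivatives with respect to $q$.

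We write \eqref{v} as
$$v_s=\cF(v):=\frac1p\,(v^{1-p}\Delta v+v).$$
Let $H=L^2(W^{p-1}dx)$, and let $D$ be the range of the compact, positive, injective operator $\phi\mapsto\Gamma*(W^{p-1}\phi)$ on $H$. We use the dilation invariant norms
$$\|\phi\|_H^2=\frac{\int W^{p-1}\phi^2}{\int W^{p+1}},\qquad\|\phi\|_D=\|W^{1-p}\Delta\phi\|_H .$$
The spaces do not depend on $q$, and the norms are uniformly equivalent for $q$'s at bounded distance. The operator $B=B_q=1+\frac1pW^{1-p}\Delta$ is self-adjoint in $H$, with domain $D$. We also put
$$U_i=\lambda_i^{-1/2}U((x-\xi_i)/\lambda_i),\qquad\mbox{so that}\quad-\Delta U_i=U_i^5 .$$

\begin{lem}\label{lem:lin}
{\rm (i)} $\|\phi/W\|_\infty+\|\nabla\phi\|_2+\|\Delta\phi\|_1\le C\|\phi\|_D$.

{\rm (ii)} $\cF$ maps a ball of fixed radius about $W$ in $D$ smoothly into $H$, with uniform bounds for each derivative. In every $C^j$,
$$\cF(W)=O(\eps),\qquad\cF'(W)-B=O(\eps),\qquad B\,\partial_qW=O(\eps).$$

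{\rm (iii)} The spectrum of $B$ lies in $(-\infty,-1]\cup[-C\eps,C\eps]\cup[\frac34,1]$. The spectral space of the middle part is within $O(\eps)$ of the span of the $\partial_qW$.
\end{lem}

\begin{proof}
(i) The first and third bounds follow from the Cauchy--Schwarz inequality, since $W^{p-1}\le Cd^{-4}$ and $\Gamma^2*d^{-4}\le Cd^{-2}$. The second follows from $\int|\nabla\phi|^2=-\int\phi\Delta\phi$.

(ii) Smoothness follows from (i), because $(W+\phi)^{1-p}=(1+\phi/W)^{1-p}W^{1-p}$. At any point, all bubbles except the nearest are $O(\eps)$. Expanding in these and in $p-5$, we get in every $C^j$
\begin{equation}\label{err}
\Delta W+W^p=\eps\sum_ie_i+O\big(\eps d^{-4}\min\{1,\eps d\}\big),
\end{equation}
where
$$e_i=U_i^5\log(\lambda_i^{1/2}U_i)+5h_iU_i^4,\qquad h_i=\sum_{j\ne i}\frac{\sqrt{3\lambda_j}}{\eps|\xi_i-\xi_j|}.$$
In $L^2(W^{1-p}dx)$ the two terms in \eqref{err} are $O(\eps)$ and $O(\eps^{3/2})$. Thus $\cF(W)=O(\eps)$. The identity $\cF'(W)\phi=B\phi+(1-p)\cF(W)\phi/W$ gives the second estimate. Differentiating the first in $q$ gives the third.

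(iii) The operator $(p-pB)^{-1}$ is unitarily equivalent to the one with kernel $w(x)\Gamma(x-y)w(y)$ on $L^2$, where $w=W^{(p-1)/2}$. By the Hardy--Littlewood--Sobolev inequality, the latter is locally Lipschitz in $w\in L^3$. Now $w-\sum_iU_i^2\mathbf 1_{\{|x-\xi_i|\le\eps^{-1/2}\}}\to0$ in $L^3$, and the terms coupling different $i$ tend to zero. So, before symmetry is imposed, the eigenvalues converge to those of $I$ copies of the one-bubble operator.

By stereographic projection, the eigenvalues of $-\Delta\phi=\nu U^4\phi$ are $\nu=1,5,\frac{35}3,\dots$. The eigenspace of $\nu=5$ is spanned by the three translations and the dilation. The corresponding values of $1-\nu/5$ are $\frac45,0,-\frac43,\dots$. Together with $B\partial_qW=O(\eps)$, this proves (iii).
\end{proof}

Let $\Pi=\Pi_q$ be the spectral projection of $B$ that removes the middle part of the spectrum.

\begin{lem}\label{lem:man}
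For small $\eps$ there are a family $V=V_q=W_q+\Phi_q$ in $D$ and a vector field $f(q)$, both equivariant under dilations, such that
\begin{equation}\label{inv}
\cF(V)=f\cdot\partial_qV,\qquad\Pi\Phi=\Phi,\qquad\Phi=O(\eps)\ \mbox{ and }\ f=O(\eps)\ \mbox{ in }C^3 .
\end{equation}
They are defined for $|\zeta|\le\frac12$ and $\sigma$ in a fixed neighbourhood of the orbits in {\rm (H)}.
\end{lem}

\begin{proof}
By Lemma \ref{lem:lin} and the implicit function theorem, $v=W_q+\phi$ with $\Pi_q\phi=\phi$ defines coordinates in a tube of fixed radius. Let $Q(v)=q$, and let $R(v)$ be the right inverse of $Q'(v)$ with range spanned by the $\partial_qW$. Take a cut-off $\chi(\sigma,\zeta)$ equal to one near the set in the statement, and consider
\begin{equation}\label{mod}
v_s=\cF(v)-(1-\chi)R(v)Q'(v)\cF(v).
\end{equation}
This agrees with \eqref{v} where $\chi=1$, and it leaves $q$ fixed where $\chi=0$.

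Since $Q'(W)$ vanishes on the range of $\Pi$, we have $Q'(W)B=O(\eps)$. So at $W+\phi$ the right side of \eqref{mod} is $B\phi+\mathcal N(\phi)$, where $\mathcal N:D\to H$ has bounded derivatives and $\mathcal N(0),\mathcal N'(0)=O(\eps)$ in every $C^j$.

The operator $B\le1$ has maximal regularity in weighted H\"older spaces on $(0,1]$, for initial values in $D$ \cite[Section 4.3]{L}. The constants are universal because $B$ is self-adjoint. The implicit function theorem, applied as in \cite[Chapter 8]{L}, shows that the time-one map of \eqref{mod} is smooth on a fixed ball of $D$, with uniform bounds, and equals
$$W+e^B\phi+O(\eps+\|\phi\|_D^2).$$

We identify $D$, with its norm at $q$, isometrically with $L^2$ by means of a multiple of $W_q^{(1-p)/2}\Delta$. We extend the map to all small $\phi$ by composing with $\Pi_q$. Lemma \ref{lem:im} then applies with $A(q)=e^{B_q}\Pi_q$, and yields $\Phi$. Time shifts and dilations take complete orbits of size $O(\eps)$ to orbits of the same kind. So the graph is invariant under both, and \eqref{inv} holds with $f=Q'(V)\cF(V)$.
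\end{proof}

Since $\partial_\sigma$ costs a factor $1/\eps$, we need one more term of $V$ to control $f$.

\begin{lem}\label{lem:exp}
We have $\Phi=\eps\sum_i\phi_i+O(\eps^{3/2})$ in $D$, in $C^2$. Here $\phi_i$ is radial about $\xi_i$, its profile depends smoothly on $(\eps\xi,\lambda)$, and $|\nabla^j\phi_i|\le C_j(1+|x-\xi_i|)^{-1-j}$.
\end{lem}

\begin{proof}
The Fredholm alternative for one bubble gives radial $\phi_i$ with this decay, and numbers $\alpha_i$, such that
$$\Delta\phi_i+5U_i^4\phi_i=-e_i+\alpha_iU_i^4\partial_{\lambda_i}U_i,\qquad\int U_i^4\phi_i\,\partial_{\lambda_i}U_i=0 .$$
Put $\Phi_1=\eps\sum\phi_i$. We have $|pW^{p-1}-5U_i^4|U_i\le C\eps d^{-4}$. Together with \eqref{err} and $\Pi\partial_qW=O(\eps)$, this gives
$$\Pi\big(B\Phi_1+\cF(W)\big)=O(\eps^{3/2}),\qquad(1-\Pi)\Phi_1=O(\eps^2).$$
On the other hand, \eqref{inv} gives $\Pi(B\Phi+\cF(W))=O(\eps^2)$. All these estimates hold in $C^2$. Since $B^{-1}\Pi:H\to D$ is bounded in every $C^j$, the lemma follows.
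\end{proof}

\begin{prop}\label{prop:red}
There is $c^*>0$ such that for small $\eps$ the system $\dot q=f(q)$ has property {\rm (H)}, with shape $(\sigma,\zeta)$. The two averages of $\dot\rho$ are $c^*\eps^3(b_j+o(1))$, with $b_1,b_2$ as in Proposition \ref{prop:part}.
\end{prop}

\begin{proof}
We call a quantity {\it regular} if it equals $I_0+\eps I_1+O(\eps^{3/2})$ in $C^1$, where $I_0,I_1$ are smooth functions of $(\eps\xi,\lambda)$ independent of $\eps$. We call $I_0$ its leading term.

Let $\chi_i$ be radial cut-offs about $\xi_i$ at a scale $c/\eps$, with supports at mutual distance at least $c/\eps$. Put $\Lambda_i=\frac12+(x-\xi_i)\cdot\nabla$ and $\dot V=f\cdot\partial_qV$. By \eqref{inv},
\begin{equation}\label{g}
g:=-\Delta V=V^p-pV^{p-1}\dot V .
\end{equation}
We compute $\int\chi_ig\nabla V$ and $\int\chi_ig\Lambda_iV$ in two ways. All estimates are in $C^1$.

\smallskip
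{\it First computation.} By \eqref{inv}, \eqref{g} and Lemma \ref{lem:lin}\,(i), we have $g=O(d^{-5})$ everywhere, and $g=U_i^5+O(\eps d^{-4})$ on the support of $\chi_i$. Hence
$$\int\chi_ig\,(x-\xi_i)=O(\eps|\log\eps|),\qquad\int\chi_id^{-5}|x-\xi_i|^2=O(|\log\eps|).$$
By Lemma \ref{lem:exp}, $M_i=\int\chi_ig$ is regular, with leading term $\int U_i^5=4\pi\sqrt{3\lambda_i}$.

Write $V=\sum_j\Gamma*(\chi_jg)+V_0$. Then $V_0=O(\eps^3)$ and $\nabla V_0=O(\eps^4)$. The term $j=i$ contributes nothing to either integral: exchange the two variables of integration, and use that $\nabla\Gamma$ is odd and $x\cdot\nabla\Gamma=-\Gamma$. For $j\ne i$ we expand $\Gamma$ about $\xi_i-\xi_j$, with a remainder of second order. This gives
\begin{equation}\label{first}
\begin{split}
\int\chi_ig\nabla V&=\sum_{j\ne i}M_iM_j\nabla\Gamma(\xi_i-\xi_j)+O(\eps^{7/2}),\\
\int\chi_ig\Lambda_iV&=\frac12\sum_{j\ne i}M_iM_j\Gamma(\xi_i-\xi_j)+O(\eps^{5/2}).
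\end{split}
\end{equation}

{\it Second computation.} We now insert the right side of \eqref{g}. Integration by parts gives
$$\int\chi_iV^p\nabla V=O(\eps^4),\qquad\int\chi_iV^p\Lambda_iV=\frac\eps{2(p+1)}\int\chi_iV^{p+1}+O(\eps^3).$$
By Lemma \ref{lem:exp}, on the support of $\chi_i$ we have
$$V=U_i+\eps\big(\phi_i+h_i+\tfrac18U_i\log\lambda_i\big)+\mathcal E_1+\mathcal E_2 .$$
Here, in $C^2$, $\mathcal E_1=O(\eps^{3/2})$ in $D$, $\mathcal E_2=O(\eps^2d)$ and $\nabla\mathcal E_2=O(\eps^2)$. The first two terms are radial about $\xi_i$.

It follows that $\int\chi_iV^{p+1}$ is regular, with leading term $\int U^6$. The same expansion shows that the matrix of the linear map
$$(\dot\xi,\dot\lambda)\mapsto\Big(-p\int\chi_iV^{p-1}\dot V\,\nabla V,\ -p\int\chi_iV^{p-1}\dot V\,\Lambda_iV\Big)_i$$
is regular. Its leading term is $(A_1\lambda_i^{-2}\dot\xi_i,\ A_0\dot\lambda_i/\lambda_i)_i$, where
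$$A_1=5\int U^4(\partial_1U)^2,\qquad A_0=5\int U^4(\tfrac12U+x\cdot\nabla U)^2 .$$
The two blocks that mix positions and scales are $O(\eps^{3/2})$, because their terms $I_0$ and $I_1$ are integrals of odd functions.

\smallskip
{\it The reduced system.} We equate the two computations and solve for $(\dot\xi,\dot\lambda)$. The result is
\begin{equation}\label{red}
\dot\lambda_i/\lambda_i=\eps R_i,\qquad\dot\xi_i=\eps^2R_i'+O(\eps^{3/2})\,\dot\lambda,
\end{equation}
with $R_i,R_i'$ regular. The leading terms of $\eps R_i$ and $\eps^2R_i'$ are
$$\frac{6\pi}{A_0}\Big(\sum_{j\ne i}\frac{\sqrt{\lambda_i\lambda_j}}{|\xi_i-\xi_j|}-c_*\eps\Big)\qquad\mbox{and}\qquad\frac{12\pi}{A_1}\lambda_i^2\sum_{j\ne i}\sqrt{\lambda_i\lambda_j}\,\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^3}.$$
Put $\pi_{ij}=\mu_i(\xi)\mu_j(\xi)/|\xi_i-\xi_j|$ and $c^*=12\pi c_*^3/A_1$. By \eqref{par}, the first expression is a positive multiple of $\eps\sum_{j\neq i}\pi_{ij}(e^{\zeta_i+\zeta_j}-1)$. At $\zeta=0$ the second is $c^*\eps^3$ times the vector field \eqref{part}.

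We pass to the time $c^*\eps^3s$ and apply Lemma \ref{lem:fast}, with $\zeta=\zeta_+$ and $r=\eps^{3/4}$. For a regular quantity, the deviation from $I_0$ and its $\zeta$-derivative are $O(\eps)$, while its $\sigma$-derivative is $O(\eps^{1/2})$. So on $|\zeta|\le r$ the quantity $\dot\lambda$ in \eqref{red} is $O(\eps^{7/4})$, with derivatives $O(\eps)$ in $(\sigma,\zeta)$. The last term of \eqref{red} thus contributes $O(\eps^{1/4})$ to $S$ and to its derivatives in $(\sigma,\zeta)$. This gives (a), and $\partial_\zeta S=O(1)$.

The form $\sum\pi_{ij}(\eta_i+\eta_j)^2$ is positive definite, so (b) holds with $\nu=c\eps^{-2}$. Finally, $Z(\cdot,0)=O(\eps^{-1})$ and $\partial_\sigma Z=O(\eps^{-3/2})$, which gives (c).
\end{proof}

The solutions $V_{q(s)}$ have finite mass, but they are positive everywhere. The last lemma lets us pass to compact support. We fix $\eps$, and let $s_1\in(0,1)$ correspond to $t_1=1/6$ in \eqref{resc}.

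\begin{lem}\label{lem:cpt}
Let $\mathcal B$ be a compact subset of a small ball about some $W_q$ in $D$, consisting of smooth functions $v_0$ with $0\le-\Delta v_0\le2v_0^p$. For large $R$ there are data $v_0^R$, with $(v_0^R)^p\in C_c^\infty$, whose solutions $v^R$ have the following property. The map $v_0\mapsto v^R(s_1)$ is continuous from $\mathcal B$ to $D$, and it converges uniformly to $v_0\mapsto v(s_1)$ as $R\to\infty$.
\end{lem}

\begin{proof}
Let $w_R=\Gamma*(-\chi(x/R)\Delta v_0)$, where $\chi$ is a radial cut-off equal to one on $B_1$ and supported in $B_2$. Then $w_R\le v_0$, and $w_R/v_0\to1$ uniformly by Lemma \ref{lem:lin}\,(i).

Fix a smooth convex function $\psi$ on $[0,\infty)$, with $\psi^p$ smooth, which vanishes near $0$ and equals $z-1$ for $z\ge2$. Put $v_0^R=R^{-2}\psi(R^2w_R)\le v_0$. On $B_{2R}$ we have $v_0^R=w_R-R^{-2}=(1+o(1))v_0$. Outside $B_{2R}$ the function $v_0^R$ is subharmonic. Therefore
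$$\Delta v_0^R\ge-3(v_0^R)^p\qquad\mbox{in }\R^3 .$$

Let $u^R$ solve \eqref{fd} with datum $(v_0^R)^p$. The last inequality shows that $(1-3t)u^R(0)$ is a subsolution for $t<1/3$. By comparison and scaling, for small $h>0$,
$$u^R(t+h)\ge(1-3h)\,u^R\big((1-3h)^{m-1}t\big).$$
Letting $h\to0$ gives $(1-3(1-m)t)u^R_t\ge-3u^R$. Together with the B\'enilan--Crandall inequality and $v^R\le v$, this yields
\begin{equation}\label{dom}
|\Delta v^R(s_1)|\le Cv^R(s_1)^p\le CW^p .
\end{equation}
In particular $v^R(s_1)\in D$.

Take a convergent sequence in $\mathcal B$, with $R$ fixed or tending to infinity. The corresponding data of \eqref{fd} converge in $L^1$. By $L^1$ contraction, equicontinuity, positivity and interior regularity, the solutions converge in $C^2_{loc}$ at time $s_1$. By \eqref{dom} and dominated convergence, they converge in $D$. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
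Choose $\gamma_1,\gamma_2$ with $c^*b_1<-\gamma_2<-\gamma_1<c^*b_2$, and fix a small $\eps$. By Proposition \ref{prop:red} and Lemma \ref{lem:steer}, there is an orbit $q_*(s)$ of $f$ for which $\rho_*(s)-\varrho(s)$ is bounded. We look for a compactly supported datum whose solution converges to $V_{q_*(s)}$.

Let $h$ and $\varpi$ be given by Lemma \ref{lem:im}\,(ii) for the time-one map of \eqref{mod}. For $v=W_q+\phi$ in the tube, put
$$\Psi(v)=\big(\varpi(q,\phi_s),\ \phi_u-h(q,\phi_s)\big).$$
Near $q_*([0,s_1])$ we identify the unstable spectral spaces of $B_q$, which are finite-dimensional, with a fixed space.

Consider the data $v_0=V_q+a$, where $a$ lies in the unstable space and $(q,a)$ ranges over a small closed ball about $(q_*(0),0)$. Let $v^{q,a}$ be the solutions. We have $\Psi(v_0)=(q,a)$.

Suppose that $\Psi(v^{q,a}(s))=(q_*(s),0)$ for some $s\in[0,s_1]$. Then the forward orbit of $v_0$ stays in the tube, so $a=0$. The solution thus lies on the invariant graph, and $q=q_*(0)$. By homotopy in $s$, the map $(q,a)\mapsto\Psi(v^{q,a}(s_1))$ has Brouwer degree one at the point $(q_*(s_1),0)$.

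These data satisfy the hypotheses of Lemma \ref{lem:cpt}. Indeed, $V_q$ is a time slice of a positive solution and $a$ is a sum of eigenfunctions, so both are smooth. Moreover $-\Delta V_q=(1+O(\eps))V_q^p$ by \eqref{g}, and $|\Delta a|\le C\|a\|_DW^p$.

For large $R$, the degree is therefore unchanged if $v^{q,a}(s_1)$ is replaced by $v^R(s_1)$. We obtain a solution $v$ with $v^p(\cdot,0)\in C_c^\infty$ and
$$\Psi(v(s_1))=(q_*(s_1),0).$$
By Lemma \ref{lem:im}\,(ii), the solution of \eqref{mod} starting from $v(s_1)$ stays close to $V_{q_*(s)}$ and converges to it in the norm of $D$ at $q_*(s)$. It remains in the region $\chi=1$, so it solves \eqref{v} and coincides with $v$.

Now \eqref{inv} and Lemma \ref{lem:lin}\,(i) give $|v(s)/W_{q_*(s)}-1|\le C\eps$ for large $s$. Since $|\xi_i|\asymp\lambda_i\asymp e^{\rho_*}\asymp e^\varrho$, this is (ii). Assertion (i) follows, because $\|W_{q_*}\|_\infty\asymp e^{-\beta\rho_*}$ and $\|v(s)\|_\infty$ is bounded above and below on bounded time intervals.
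\end{proof}

\section{Comments and open problems}

\noindent{\bf 1.} Each periodic orbit of the horseshoe gives a solution of finite mass with $v(x,s+s_0)=\lambda^{-\beta}v(x/\lambda,s)$ for some $s_0>0$ and $\lambda<1$. So the equation in \eqref{fd} has infinitely many discretely self-similar solutions.

\medskip
\noindent{\bf 2.} The theorem is proved only for $n=3$ and $m$ near $1/5$, and neither $m_0$ nor $I$ is explicit. The dimension matters in Proposition \ref{prop:part}. The coupling between two polygons has relative size $1/\log k$, which is much larger than the effect $1/k$ of adding one vertex. This lets integers play the role of the real parameters $\omega_a$. For $n\ge4$ other configurations would be needed. We have not treated the Dirichlet problem either.

\medskip
\noindent{\bf 3.} Our data are finely tuned, since the relative amplitudes and the scales of the bubbles are unstable. We expect that generic compactly supported data vanish at the anomalous rate. Theorem \ref{thm1} shows that no countable list of exponents can cover all such data.

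\medskip
\noindent{\bf 4.} It would be interesting to determine the whole set of exponents $\theta$ attained by compactly supported data. In particular, is the anomalous exponent its smallest element?

\bigskip
\noindent{\bf Key words:} Fast diffusion, extinction rate, compactly supported data, bubbles, invariant manifold, horseshoe.

\medskip
\noindent{\bf MSC 2020:} 35K67, 35B40, 37L10, 37D45

\end{document}
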